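\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wc}{\widetilde\chi}

\title{Wave operators for $N$ particles on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the wave operators of any number of particles on the line, with arbitrary masses and repulsive interactions (smooth of finite range, or of contact type), are bounded on $L^p$ for all $1<p<\infty$.
\end{abstract}
\maketitle

\section{Introduction}
The wave operators of a Schr\"odinger operator $H=H_0+V$, $H_0=-\Delta$, are the strong limits
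$$W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}.$$
They intertwine $H$ and $H_0$, so their $L^p$-boundedness carries the estimates of the free equation over to $H$. For potentials which decay at infinity the theory goes back to Yajima \cite{Y}; see \cite{CMY} for recent results. On the line, boundedness holds for $1<p<\infty$ and fails in general at the endpoints \cite{We,AY,DF}, and point interactions are treated in \cite{DMW}. Our purpose is to obtain the same range for the $N$-body Hamiltonian
\begin{equation}\label{H}
H=-\sum_{i=1}^N m_i^{-1}\partial_{q_i}^2+\sum_{i<j}V_{ij}(q_i-q_j),\qquad q_i\in\R,
\end{equation}
whose potential does not decay along the collision hyperplanes. The masses $m_i>0$ are arbitrary, and one of the following is assumed for all pairs:
\begin{itemize}
\item[(A)] $V_{ij}\in C_c^\infty(\R)$ is real, not identically zero, and $yV_{ij}'(y)\le0$;
\item[(B)] $V_{ij}=c_{ij}\delta$ with $c_{ij}>0$.
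\end{itemize}
There is no smallness condition. We show that $e^{itH_0}e^{-itH}$ is bounded on $L^p$, $1<p<\infty$, uniformly in $t$. Hence so are $W_\pm$ and $W_\pm^*$.

The $L^2$ theory of $N$-body scattering is classical: see Lavine \cite{L1,L2} for repulsive forces, Iorio and O'Carroll \cite{IO} for weak ones, and \cite{SS,G,DG} for asymptotic completeness. Much less is known in $L^p$. Hong \cite{Ho} proved Strichartz estimates for small interactions between particles in dimension at least three. On the line, no interaction is small at low relative velocity. Moreover, outside the solvable models of McGuire \cite{M}, repeated collisions produce diffraction. For three particles this was studied, at the level of eigenfunction asymptotics, in \cite{BLNO,BL}. To our knowledge no $L^p$ bound with $p\ne2$ was known for the wave operators of a non-solvable system (\ref{H}) with $N\ge3$.

We argue by induction on subsystems. A uniform resolvent estimate shows that the evolution almost commutes with the conformal symmetries of the free equation. It therefore behaves like a pseudodifferential operator in $|x|^2$ whose symbol acts on the sphere, and it is enough to test it on spherical waves. Such a wave comes near the total collision $x=0$ at one time only. Its dyadic pieces can then be propagated by a bounded number of subsystem evolutions.

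Section 2 fixes the notation and lists the known facts that we use. Section 3 contains the proof, and ends with dispersive, Strichartz and multiplier estimates as applications. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$.

\section{Preliminaries}
We assume (A), so that $V_{ij}\ge0$; case (B) will be obtained as a limit. Put $x_i=\sqrt{m_i}\,q_i$, so that $H_0=-\Delta$. For a pair $\alpha=(i,j)$ write $y_\alpha=q_i-q_j=\la e_\alpha,x\ra$. By a \emph{system} we mean an operator
$$H=H_0+V,\qquad V=\kappa\sum_\alpha V_\alpha(y_\alpha),\qquad 0<\kappa\le1,$$
on $L^2(X)$. Here $\alpha$ runs over the pairs lying within the blocks of a partition of $\{1,\dots,N\}$, and $X\subset\R^N$ is a subspace of dimension $n$ containing these $e_\alpha$. The \emph{rank} is the dimension of their span. \emph{All constants are independent of $\kappa$.} We set
$$U(t)=e^{itH_0}e^{-itH},\qquad B[t]=e^{itH_0}Be^{-itH_0},\qquad D=-i\nabla .$$

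Suppose that the $e_\alpha$ span $X$. For a unit vector $\omega$, let $H_\omega$ be obtained by keeping the pairs with $e_\alpha\perp\omega$. It is a system of smaller rank, and $H_\omega=D_z^2+H^\omega$, where $z=\la x,\omega\ra$ and $H^\omega\ge0$ acts on $\omega^\perp$. By compactness there are finitely many $\omega$ and numbers $\delta_\omega\le1/100$ such that the caps $|\hat x-\omega|<\delta_\omega$ cover the unit sphere $S$, and
\begin{equation}\label{cap}
H=H_\omega\quad\text{on}\quad\{|\hat x-\omega|\le10\delta_\omega,\ |x|\ge C\},\qquad \hat x=x/|x| .
\end{equation}
Let $j_\omega(\hat x)$ be a smooth partition of unity subordinate to these caps. Put $\delta_0=\min\delta_\omega$, and fix $\eps>0$ small compared with $\delta_0^2$ and $1/C$.

A \emph{window} is a real function $\vp\in C_c^\infty((1-\eps,1+\eps))$. Given a frequency $\lambda>0$, we abbreviate $\vp(\sqrt H/\lambda)$ to $\vp(H)$. We denote by $\vp,\vp_1,\vp_2,\dots$ windows each of which equals $1$ near the support of the preceding one. To a radius $R$ we attach
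$$\tau=R/\lambda,\qquad \ell=\lambda R .$$
Unless stated otherwise $R\gtrsim R_\lambda:=\max(1,1/\lambda)$. We write $\one_R$ for the indicator of $|x|\le R$. Let $\chi$ be smooth and radial with $\one_1\le\chi\le\one_2$, and put $\chi_{\le R}=\chi(x/R)$. For $R=2^kR_\lambda$ let $\chi_R=\chi_{\le R}-\chi_{\le R/2}$ if $k\ge1$, and $\chi_R=\chi_{\le R}$ if $k=0$. Sums over $R$ run over these values. Finally, $\wc_R$ stands for $c(x/R)$ with some fixed radial $c\in C_c^\infty(X\setminus0)$, which may change between occurrences.

A family of operators is called \emph{good} if for every $1<p<\infty$
$$\Big\|\Big(\sum|B_if_i|^2\Big)^{1/2}\Big\|_p\le C_p\Big\|\Big(\sum|f_i|^2\Big)^{1/2}\Big\|_p$$
for all members $B_i$. This is the $R$-boundedness of operator-valued multiplier theory \cite{Ws}. A family is \emph{admissible} if all its conjugates $B[s]$, $s\in\R$, form a good family. The following facts are standard consequences of vector-valued Calder\'on--Zygmund theory and interpolation \cite{Gr}.
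\begin{itemize}
\item[(i)] Both properties pass to sums, products, adjoints, averages, strong limits and tensor products with the identity. The best $C_2$ is the supremum of the norms, and the best $C_p$ is log-convex in $1/p$.
\item[(ii)] If the functions $m$ satisfy $|\partial^\beta m(\xi)|\le C_\beta|\xi|^{-|\beta|}$, the families $m(D)$ and $m(x)$ are admissible, with constants controlled by finitely many $C_\beta$. Indeed $m(x)[s]=e^{-i|x|^2/4s}m(2sD)e^{i|x|^2/4s}$. Applied in the variable $y_\alpha$, this shows that $V$ is admissible. The use of such conjugates goes back to \cite{JSS}.
\item[(iii)] If the families $B_{i,k}$, $\sum_k\pm a_{i,k}$ and $\sum_k\pm b_{i,k}$ are good, so is $\sum_ka_{i,k}B_{i,k}b_{i,k}$, by Khintchine's inequality and duality. By (ii), this applies to dyadic frequency cutoffs, and to the operators $\wc_R[s]$ with $s$ independent of $R$.
\item[(iv)] Let a family depend on $(\lambda,R)$, among other parameters. We call it \emph{negligible} if its $L^2$ norms are $O(\ell^{-M})$ for every $M$, and write $B\approx B'$ if $B-B'$ is negligible. We call it \emph{tempered} if, for each $p$, the members with $\ell\le2^k$ have constant $O(2^{Ck})$. By (i), in a tempered negligible family the members with $\ell\sim2^k$ have constant $O(2^{-Mk})$ for every $M$. So such a family is good, and remains good after summation over dyadic $R$. The same holds for admissibility, when the conjugates $B[s]$ are included in the family.
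\end{itemize}

We also need some facts on $L^2$. Let
$$A=\tfrac12(x\cdot D+D\cdot x),\qquad A_\eta=e^{i\eta|x|^2}Ae^{-i\eta|x|^2}=A-2\eta|x|^2 .$$
\begin{itemize}
\item[(v)] (\emph{Finite speed} \cite{CGT}) Let $F$ be even and bounded, with $\widehat F$ supported in $[-d,d]$. Then $F(\sqrt H)$ enlarges supports by at most $d$, and $F(\sqrt H)f$ depends only on the potential within distance $d$ of $\operatorname{supp}f$. For general even $F$, both statements hold with an error $O(d^{-k}\|F^{(k)}\|_\infty)$. Let $|t|\lesssim\tau$ and $\psi\in C_c^\infty((-\infty,b^2))$. By non-stationary phase, both hold for $e^{-itH}\psi(H/\lambda^2)$ with negligible error and $d=2b\lambda|t|+cR$, for any fixed $c>0$.
\item[(vi)] Let $K,K'$ be self-adjoint. If the $k$-th derivative of $\theta\mapsto e^{i\theta K'}Be^{-i\theta K}$ has norm $O(b^k)$, then
$$\|\one(K'\in I')\,B\,\one(K\in I)\|\lesssim\big(b/\operatorname{dist}(I,I')\big)^k .$$
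\item[(vii)] (\emph{Conformal transformations} \cite{N}) Let $\gamma(t)>0$ be affine, and put
$$h(t)=\frac{t}{\gamma(0)\gamma(t)},\qquad M(t)f=\gamma^{-n/2}e^{i\gamma'|x|^2/4\gamma}f(x/\gamma).$$
Then $U^\gamma(t):=M(t)e^{-ih(t)H}M(0)^{-1}$ is the propagator from $0$ to $t$ of $H_0+\gamma(t)^{-2}V(x/\gamma(t))$. We use two cases:
\begin{align}
\gamma&=1+4\nu\theta t,& M(0)&=e^{i\theta\nu|x|^2},& h&=t/\gamma;\label{g1}\\
\gamma&=e^\theta+8\eta t\sinh\theta,& M(0)&=e^{-i\theta A_\eta},& h&=\frac{t}{1+(1+4\eta t)(e^{2\theta}-1)}.\label{g2}
\end{align}
\item[(viii)] (\emph{Kato smoothing} \cite{K}) If $v$ is a bounded function and $v(H-z)^{-1}v$ is bounded uniformly in $z\notin\R$, then $f\mapsto ve^{-itH}f$ maps $L^2$ to $L^2_{t,x}$, and $F\mapsto\int_0^tve^{-i(t-s)H}vF(s)\,ds$ is bounded on $L^2_{t,x}$.
\item[(ix)] (\emph{Asymptotic completeness} \cite{SS,G,DG}) If no system of positive rank has an eigenvalue, the wave operators of every system exist and are unitary.
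\end{itemize}

\section{Wave operators for $N$ particles on the line}
The starting point is a resolvent estimate which is uniform in the energy. Its low energy part uses the commutator of Lavine \cite{L1,L2}.

\begin{theorem}\label{res}
For every system and every $b>0$, the function $v=\kappa^{1/2}\sum_\alpha\one(|y_\alpha|\le b)$ satisfies $\sup_{z\notin\R}\|v(H-z)^{-1}v\|\le C$.
\end{theorem}
\begin{proof}
In this proof we dilate so that the potentials become $\kappa^{-1}V_\alpha(y/\kappa)$, and we denote these by $V_\alpha$. Their integrals are fixed and their supports are bounded. Let $\Gamma_{\alpha,y}$ be the restriction to the hyperplane $y_\alpha=y$, and let $\mathcal R(z)=(H-z)^{-1}$. It suffices to prove
\begin{equation}\label{tr}
\|\Gamma_{\alpha,y}\mathcal R(z)\Gamma_{\beta,y'}^*\|\lesssim\la y\ra^3\la y'\ra^3 .
\end{equation}
We use induction on the rank. By Fourier transformation in the free directions we may assume that the $e_\alpha$ span $X$.

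\emph{Bounded $z$.} Let $g(y)=\la y/L\ra^{-1}$, and let $\Phi$ be even with $\Phi''=g^2$. Put $a=\sum_\alpha m_im_j\Phi(y_\alpha)$ and $Q=i[H,a]$. Then
$$i[H,Q]=4D\cdot a''D-\Delta^2a-2\nabla a\cdot\nabla V,$$
$$\nabla a\cdot\nabla V_{ij}=V_{ij}'(q_i-q_j)\sum_km_k\big(\Phi'(q_i-q_k)-\Phi'(q_j-q_k)\big),$$
where $k$ runs over the block of $i,j$. Every term of the last expression is $\le0$. Keeping those with $k=i,j$, we see that $i[H,Q]$ dominates a sum over $\alpha$ of positive multiples of the forms, in the variable $y_\alpha$,
$$\int\big(4g^2|u'|^2-(g^2)''|u|^2\big)dy+c\int|u|^2d\mu,\qquad d\mu=|V_\alpha'\Phi'|\,dy .$$
For large $L$ the mass of $\mu$ is comparable to $\int V_\alpha$. With $w=gu$, the first integral equals
$$\int\big(4|w'|^2+2(\log g)''|w|^2\big)dy\ge4\|w'\|^2-2L^{-2}\int_{-L}^L|w|^2 .$$
Integrate $|w(y)|^2\le2|w(y_1)|^2+2\big|(y-y_1)\int_{y_1}^y|w'|^2\big|$ in $y$, and average in $y_1$ against $\mu$. This bounds the subtracted term by $3\|w'\|^2+CL^{-1}\int|w|^2d\mu$. So, for a fixed large $L$, the form is $\gtrsim\|w'\|^2+\int|w|^2d\mu\gtrsim\|\la y\ra^{-3}u\|^2$.

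Put $\rho=\sum\la y_\alpha\ra^{-3}$ and $u=\mathcal R(z)\rho F$. We have $|\operatorname{Im}z|\,\|u\|_{H^1}^2\lesssim\|F\|\|\rho u\|$. Since $V\ge0$, also $\|\rho\nabla u\|\lesssim\|\rho u\|+\|F\|$. Therefore
$$\|\rho u\|^2\lesssim\la u,i[H,Q]u\ra\lesssim\|F\|\,(\|\rho u\|+\|F\|),$$
and $\rho\mathcal R(z)\rho$ is bounded. For a large negative $z_1$, the energy estimate shows that $\mathcal R_1=\mathcal R(z_1)$ maps $H^{-1}$ to $H^1$, also after conjugation by $\la y_\alpha\ra^{\pm3}$. Now (\ref{tr}) follows from
$$\mathcal R(z)=\mathcal R_1+(z-z_1)\mathcal R_1^2+(z-z_1)^2\mathcal R_1\mathcal R(z)\mathcal R_1 .$$

\emph{Large $|z|=\lambda^2$.} Put
$$\|u\|_\alpha=\sup_y\la y\ra^{-3}\|\Gamma_{\alpha,y}u\|,\qquad \|f\|_\alpha'=\int\la y\ra^3\|\Gamma_{\alpha,y}f\|\,dy .$$
Then $\|V_\alpha u\|_\alpha'\lesssim\|u\|_\alpha$. Convolution with a measure of bounded mass and third moment is bounded in these norms. Let
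$$f=\sum f_\beta,\qquad u=\mathcal R(z)f,\qquad \mathcal N=\sum_\beta(\|f_\beta\|_\beta'+\|u\|_\beta).$$
Fix $\psi_0\in C_c^\infty(X\setminus0)$ equal to $1$ for $\frac12\le|\xi|\le2$. Since $(H_0-z)u=f-Vu$ and $\|\Gamma_{\alpha,y}(H_0+\lambda^2)^{-1/2}\|\lesssim\lambda^{-1/2}$,
\begin{equation}\label{ell}
\|(1-\psi_0(D/\lambda))u\|_\alpha\lesssim\lambda^{-1}\mathcal N .
\end{equation}
Let $\Theta_\alpha=1-\chi(\la e_\alpha,D\ra/\delta\lambda)$, where $\delta$ is small and $\delta\lambda\ge1$. We claim that
\begin{equation}\label{T}
\|\Theta_\alpha u\|_\alpha\le C_\delta\lambda^{-1/2}\mathcal N .
\end{equation}
By (\ref{ell}) it is enough to treat $g=\psi(D/\lambda)u$, where $\psi\in C_c^\infty$ and, say, $\la e_\alpha,\xi\ra\ge\delta$ on $\operatorname{supp}\psi$. There $\la e_\alpha,\xi\ra$ agrees with a smooth function $\sigma\ge\delta/2$ which is constant near infinity. Let $w=\la\lambda(y_\alpha-y)/K\ra^{-1}$, and let $a(y_\alpha)$ be a bounded primitive of $\lambda w^2/K$. As $[\sigma(D/\lambda),w]w^{-1}=O(1/K)$, a large $K=K(\delta)$ gives
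$$\lambda\|\Gamma_{\alpha,y}g\|^2\lesssim\lambda^2\|wg\|^2\le C_\delta\la g,i[H_0,a]g\ra\le C_\delta\mathcal N^2 .$$
The first step is Bernstein's inequality. The last uses $(H_0-z)g=\psi(D/\lambda)(f-Vu)$, which also yields $|\operatorname{Im}z|\|g\|^2\lesssim\mathcal N^2$. This proves (\ref{T}).

The argument did not require $\alpha$ to be a pair of the system. Apply it to $H_\omega$, use the induction hypothesis and take adjoints. For every pair $\beta$ of $H_\omega$ and every $\alpha$ we get
\begin{equation}\label{T'}
\|(H_\omega-z)^{-1}\Theta_\alpha f\|_\beta\le C_\delta\lambda^{-1/2}\|f\|'_\alpha .
\end{equation}

Now let $\psi=(\psi_0j_\omega)(D/\lambda)$. Then
$$(H_\omega-z)\psi u=\psi f-\sum_{e_\alpha\not\perp\omega}\psi V_\alpha u+\sum_{e_\alpha\perp\omega}[V_\alpha,\psi]u .$$
If $e_\alpha\not\perp\omega$, then $\psi=\psi\Theta_\alpha$ for small $\delta$. If $e_\alpha\perp\omega$, let $\psi^\alpha$ be the multiplier obtained by composing the symbol of $\psi$ with the projection on $e_\alpha^\perp$. It commutes with $V_\alpha$, and $(\psi-\psi^\alpha)(1-\Theta_\alpha)$ is $O(\delta)$ in our norms. Up to $O(\delta)$, the commutator is therefore $V_\alpha(\psi-\psi^\alpha)\Theta_\alpha-\Theta_\alpha(\psi-\psi^\alpha)V_\alpha$. From (\ref{T}), (\ref{T'}) and the induction hypothesis we obtain, for all $\beta$,
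$$\|\psi u\|_\beta\lesssim\sum\|f_\alpha\|_\alpha'+(\delta+C_\delta\lambda^{-1/2})\mathcal N .$$
Sum over $\omega$ and add (\ref{ell}). Taking $\delta$ small and then $\lambda$ large gives $\mathcal N\lesssim\sum\|f_\alpha\|'_\alpha$, which is (\ref{tr}).
\end{proof}

In particular there are no eigenvalues, and (ix) applies. Next, for $\gamma$ near $1$ we have $\gamma^{-2}V(x/\gamma)-V=vB_\gamma v$, where $B_\gamma\in L^\infty$ is smooth in $\gamma$. By (viii), the Dyson series of $H+vB(t)v$ converges for small $\|B\|_\infty$, uniformly in time. This proves the following.
\begin{itemize}
\item[(S)] \emph{If $|\nu t|\lesssim1$ in (\ref{g1}), or $|\eta t|\lesssim1$ in (\ref{g2}), then each $\theta$-derivative of $U^\gamma(t)$ at $\theta=0$ is uniformly bounded.}
\end{itemize}

From now on the $e_\alpha$ span $X$. We call $B$ \emph{$(\eta,\nu)$-regular} if $B$ and its iterated commutators with $A_\eta$ and $\nu|x|^2$ are bounded by constants depending only on their length. It is enough to check the two generators separately. Indeed $[A_\eta,\nu|x|^2]=-2i\nu|x|^2$, and a function of two variables with bounded pure derivatives of all orders has bounded mixed derivatives.

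A \emph{bump centred at $t$} is a function $\zeta(s)=\tau^{-1}\zeta_0((s-t)/\tau)$, where $\zeta_0\in C_c^\infty$ is fixed, nonnegative and of integral $1$. A \emph{transfer operator} centred at $t$ is
$$Z=\int\zeta(s)\,e^{isH'}c(x/R)\,e^{-isH}ds,\qquad c\in C_c^\infty(X),\quad H'=H\text{ or }H_\omega .$$
These are finite time versions of the operators of Deift and Simon \cite{DS}. The next two lemmas hold for all $R>0$.

\begin{lemma}\label{reg}
\begin{itemize}
\item[(a)] $\vp(H)c(x/R)$ is $(0,1/\tau)$-regular for $c\in C_c^\infty$.
\item[(b)] If $|t|\lesssim\tau$ and $\operatorname{dist}(I,I')\gtrsim R$, then $\one(|x|\in I')Z\one(|x|\in I)\approx0$.
\item[(c)] If $\tau\lesssim t$, then $Z$ is $(-1/4t,\ \tau/t^2)$-regular.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $\vp(H)=\int\lambda^2\psi(\lambda^2s)e^{-isH}ds$ with $\psi$ Schwartz. By (\ref{g2}) with $\eta=0$,
\begin{equation}\label{dil}
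e^{-i\theta A}e^{-isH}e^{i\theta A}=U^\gamma(e^{2\theta}s).
\end{equation}
A change of variable and (S) bound the commutators with $A$. We can also write $\vp(H)=\int\lambda\psi_1(\lambda s)\cos(s\sqrt H)\,ds$ with $\psi_1$ Schwartz. By (v), $\cos(s\sqrt H)c(x/R)$ changes $|x|^2$ by at most $b=|s|(CR+|s|)$. By Bernstein's inequality its $k$-th commutator with $|x|^2$ is $O(b^k)$. Integration in $s$ gives $O(\tau^k)$ when $\ell\gtrsim1$, which is the only case in which (a) is asserted or used.

(b), (c) By (vii),
$$M(0)ZM(0)^{-1}=\int\zeta(h(s))h'(s)\,U'^{\gamma}(s)^*\,c\big(x/\gamma(s)R\big)\,U^\gamma(s)\,ds,$$
where $U'^\gamma$ refers to $H'$. Take (\ref{g1}) with $\nu=1/\tau$ in case (b). In case (c) take (\ref{g1}) with $\nu=\tau/t^2$, and (\ref{g2}) with $\eta=-1/4t$. Each time (S) applies, and on the support of $\zeta$ all $\theta$-derivatives of $h$ are $O(\tau)$. So the integral has bounded $\theta$-derivatives. This is (c), and (b) follows from (vi) because $R^2/\tau=\ell$.
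\end{proof}

Part (b) below is a minimal velocity estimate of the type in \cite{HSS}, here uniform in the energy.

\begin{lemma}\label{prop}
\begin{itemize}
\item[(a)] If $|\beta|\lesssim1/\tau$, then
$$\one\big(|A_\beta|\ge(1+2\eps)\ell+3|\beta|R^2\big)\,\vp(H)\one_R\approx0 .$$
\item[(b)] Let $T=\tau/\eps$ and $|t-T|\le\tau$. Then $e^{-itH}\vp(H)\one_{4R}$ is negligible outside the shell $\big||x|-2\lambda T\big|\le C_1\eps\lambda T$, where $C_1$ is an absolute constant.
\item[(c)] If $\tau\lesssim t$, then $\one_Re^{-itH}\vp(H)\one(|A_{-1/4t}|\ge C\ell)\approx0$, where $C$ depends only on the bound for $\tau/t$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $\ell$ is large.

(a) Let $u=\vp(H)\one_R$ and $B=c(x/R)\vp_1(H)$, where $0\le c\le\one_{1+\eps/4}$ and $c=1$ near the unit ball. Then $u\approx Bu$ by (v). Let $\Lambda$ be the threshold in the statement. Since $H_0\le H$, we have $\|A_\beta B\|\le(1-2c_0)\Lambda$ for some $c_0>0$. Put $n(a)=\|\one(|A_\beta|\ge a)u\|$. By Lemma \ref{reg}(a) and (vi),
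$$n(a)\le(1-c_0)\,n(a-\sqrt\ell)+O(\ell^{-M}),\qquad a\ge(1-c_0)\Lambda .$$
Iterate this $\lfloor c_0\sqrt\ell\rfloor$ times.

(b) The upper bound on $|x|$ is (v). For the lower bound, split $\vp(H)$ into $O(\sqrt\ell)$ smooth pieces of width $d=\lambda^2/\sqrt\ell$ in the energy. The piece centred at $E$ contributes
$$B=\int e^{-isH}e^{i(s-t)E}\,d\,\psi(d(s-t))\,ds,$$
with $\psi$ in a bounded set of Schwartz functions. By (\ref{dil}),
$$e^{-i\theta(A-2tE)}Be^{i\theta A}=\int U^\gamma(s)\,e^{i(2\theta t+e^{-2\theta}s-t)E}\,d\,\psi(d(e^{-2\theta}s-t))\,e^{-2\theta}ds .$$
At $\theta=0$ the phase has first derivative $2(t-s)E$ and higher derivatives $O(|s|E)$. So the $k$-th derivative of the integral is $O(\ell^{k/2})$. By (vi), $B$ increases $A$ by $2tE$ to within $\ell$, up to a negligible error. By (a), initially $A\ge-5\ell=-5\eps\lambda^2T$. Hence at time $t$ we have $A\ge2\lambda^2T(1-O(\eps))$. The adjoint of (a), with $\vp_1$, now gives $|x|\ge2\lambda T(1-O(\eps))$.

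(c) Take $\eta=-1/4t$ in (\ref{g2}). Then $h(t)=t$ and $M(t)=e^{i\theta A_{-\eta}}$, so $e^{i\theta A_{-\eta}}e^{-itH}e^{i\theta A_\eta}=U^\gamma(t)$. Combine (S), (vi) and the adjoint of (a) with $\beta=-\eta$.
\end{proof}

After the time $T=\tau/\eps$, the evolution can be handed over to the subsystems for ever.

\begin{proposition}\label{out}
Let $R\ge R_\lambda$, and let $\zeta$ be a bump supported in $[T-\tau,T]$. There are transfer operators $Z_\omega$, formed with $\zeta$ and $H'=H_\omega$, such that, uniformly in $s\ge T$,
$$e^{-isH}\vp(H)\one_{4R}\approx\sum_\omega e^{-isH_\omega}\vp_1(H_\omega)Z_\omega\vp(H)\one_{4R}.$$
\end{proposition}
\begin{proof}
Let the cutoff $c_\omega$ of $Z_\omega$ be $j_\omega$ times a radial function which equals $1$ on the shell of Lemma \ref{prop}(b) and is supported in a shell twice as wide. Write
$$e^{-iTH}\vp(H)=\int\zeta(t)\,e^{-i(T-t)H}\vp_1(H)\,e^{-itH}\vp(H)\,dt$$
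and insert $\sum c_\omega$ to the right of $\vp_1(H)$. By (v) and (\ref{cap}) we obtain the assertion for $s=T$.

Fix $\omega$, and put $\delta=\delta_\omega$ and $B=Z_\omega\vp(H)\one_{4R}$. By Lemma \ref{reg}(b), $B\approx\one_{5R}B$. On $\operatorname{supp}c_\omega$ we have $z\ge2\lambda T(1-\delta^2/2-O(\eps))$. Let $F\in C_c^\infty((-\infty,1-\frac34\delta^2))$ equal $1$ on $[-2,1-\delta^2]$. Non-stationary phase in the variable $z$ gives
$$F(D_z/\lambda)\,\chi(z/5R)\,e^{itH_\omega}c_\omega\approx0,\qquad t\in\operatorname{supp}\zeta .$$
So $F(D_z/\lambda)B\approx0$. Up to a negligible error, on the range of $\vp_1(H_\omega)B$ we therefore have $1-\delta^2\le D_z/\lambda\le1+\eps$, and hence $H^\omega\le3\delta^2\lambda^2$. Thus
$$\vp_1(H_\omega)B\approx B_1:=F_1(D_z/\lambda)F_2(H^\omega/\lambda^2)\one_{6R}\,\vp_1(H_\omega)B,$$
with $F_1,F_2$ smooth and supported in $(1-2\delta^2,1+2\delta^2)$ and $(-1,4\delta^2)$.

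Let $u(s)=e^{-isH_\omega}B_1$ for $s\ge T$. By the free motion in $z$ and by (v) for $H^\omega$, $u(s)$ is $O((\lambda^2s)^{-M})$ outside the ball $|x/2\lambda s-\omega|\le3\delta$. Also $u(s)=\psi(H_\omega/\lambda^2)u(s)$ for a cutoff $\psi$ equal to $1$ on $[0,4]$. By (v) and (\ref{cap}), for $s\le s'\le(1+\eps)s$,
$$e^{-i(s'-s)H}\psi(H/\lambda^2)u(s)=u(s')+O((\lambda^2s)^{-M}).$$
The case $s'=s$ shows that $\psi(H/\lambda^2)$ can be dropped. Summing the errors along a geometric sequence of times gives $e^{-i(s-T)H}u(T)\approx u(s)$.
\end{proof}

We turn to $L^p$. \emph{Until Theorem \ref{main} we assume that $\{U(t)\}_{t\in\R}$ is good for all systems of smaller rank.} Since $U(t)[s]=U(s+t)U(s)^*$, the operators $U_\omega(t)=e^{itH_0}e^{-itH_\omega}$ are then admissible. So are the unitary wave operator $W_\omega$ of $H_\omega$ and the operators $\vp(H_\omega)=W_\omega\vp(H_0)W_\omega^*$. We begin with a crude bound.

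\begin{proposition}\label{PB}
The family $(U(t)\vp(H))[s]$, with $|t|\lesssim\tau$ and $s\in\R$, is tempered.
\end{proposition}
\begin{proof}
Fix $p$, and a large integer $M$. Write $e^{-itH}\vp(H)=\sum_{k\ge0}F_k(\sqrt H)$, where $F_k$ is even, $\widehat F_k$ is supported in $[-2^kR,2^kR]$, and each Schwartz seminorm of $F_k(\lambda\,\cdot)$ is $O(\ell^C2^{-kM})$. Let $\rho=K2^kR$ with $K$ large. By (v), in $e^{itH_0}F_k(\sqrt H)(1-\chi_{\le\rho})j_\omega$ we may replace $H$ by $H_\omega$. Since
$$e^{itH_0}F_k(\sqrt{H_\omega})=W_\omega[t]\,e^{itH_0}F_k(|D|)\,W_\omega^*,$$
these terms are controlled by (ii). There remains $e^{itH_0}\chi_{\le3\rho}F_k(\sqrt H)\chi_{\le\rho}$.

On both sides of $F_k(\sqrt H)$ insert the partition of unity made of $\chi_{\le K}$ and the functions $(\chi_{\le r}-\chi_{\le r/2})j_\omega$, where $r=2^iK\lesssim\rho$. To the first we assign $r=K$. Put $\sigma=\delta_0\min(r,1/\lambda)$. Each member $c$ of the partition factors as
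$$c=c_1N\Lambda,\qquad N=\Phi(\sigma\sqrt{H'})\one_{3r}.$$
For $c=\chi_{\le K}$ take $c_1=1$, $H'=H_0$, $\Phi=\la\cdot\ra^{-2M}$ and $\Lambda=(1+\sigma^2H_0)^Mc$. Otherwise take $c_1=c$, $H'=H_\omega$ and $\Lambda=\one_{3r}\Phi(\sigma\sqrt H)^{-1}$. Here $\Phi\sim\la\cdot\ra^{-2M}$ is the convolution of $\la\cdot\ra^{-2M}$ with a nonnegative even Schwartz function with spectrum in $[-1,1]$, and the factorization follows from (v).

As $V\ge0$, we have $\|(1+H/\lambda^2)^{-n}\|_{2\to\infty}\lesssim\lambda^{n/2}$. Together with local elliptic regularity for the first cutoff, this gives, for two members of the partition,
\begin{equation}\label{mid}
\|\Lambda F_k(\sqrt H)\widetilde\Lambda^*\|\lesssim\ell^C2^{-kM}(\lambda\sigma)^{n/2}(\lambda\widetilde\sigma)^{n/2}.
\end{equation}

Let $1<q_0<q<\min(p,p')$, and let $\mathcal M_qg=(\mathcal M|g|^q)^{1/q}$, where $\mathcal M$ is the maximal function. We claim that, with $d=\sigma+|s|/\sigma$,
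\begin{equation}\label{mol}
\|N^*e^{-isH'}g\|_2\lesssim(r/\sigma)^{2n}d^{n/2}\inf_{|x|\le d}\mathcal M_qg .
\end{equation}
By the induction hypothesis, $\Phi(\sigma\sqrt{H'})e^{-isH'}$ has the free $L^{q_0}\to L^{q_0'}$ bound $(\sigma d)^{-n(1/q_0-1/2)}$. By H\"older's inequality, $N^*e^{-isH'}$ maps $L^{q_0}$ to $L^2$ with norm $\lesssim(r/\sigma d)^{n(1/q_0-1/2)}$. By (v), on functions supported in $|x|\sim2^jdr/\sigma$ its $L^2$ norm is $O(2^{-jM})$. Interpolating to $L^q$ and summing over $j$ gives (\ref{mol}), if $M$ is large.

Up to good factors, the operator to be estimated is
$$B=e^{i(s+t)H'}N\,\big(\Lambda F_k(\sqrt H)\widetilde\Lambda^*\big)\,\widetilde N^*e^{-is\widetilde H'} .$$
Let $d=\sigma+|s+t|/\sigma$ and $\widetilde d=\widetilde\sigma+|s|/\widetilde\sigma$. If $\widetilde d/d\sim2^j$, then (\ref{mol}) bounds $|\la Bf,g\ra|$ by the right side of (\ref{mid}) times
$$(2^k\ell)^{4n}\,2^{jn/2}\int\mathcal M_qf(2^jx)\,\mathcal M_qg(x)\,dx .$$
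By the Fefferman--Stein inequality, these $B$ have constant at most a multiple of (\ref{mid}) times $(2^k\ell)^{4n}2^{jn(1/2-1/p)}$. Moreover $2^{|j|}\lesssim\ell/(\lambda\sigma\cdot\lambda\widetilde\sigma)$. Since $|1/2-1/p|<1/2$, the sum over $j$, over the dyadic values of $\lambda r$ and $\lambda\widetilde r$, and over $k$ is $O(\ell^C)$.
\end{proof}

We shall meet averages of products
\begin{equation}\label{word}
e^{itH_0}L_0c_1L_1\cdots c_kL_k,\qquad L_i=e^{-it_iH_i}\vp^{(i)}(H_i),\quad t=\sum t_i,
\end{equation}
of bounded length. Here the $c_i$ are cutoffs, the $\vp^{(i)}$ are windows, and $H_i$ is $H$ or some $H_\omega$. We call the $L_i$ \emph{legs}. By inserting factors $e^{-isH_0}e^{isH_0}$, one writes (\ref{word}) as a product of conjugates of the $c_i$ and of the $e^{it_iH_0}L_i$. So it can be estimated one leg at a time.

\begin{lemma}\label{legs}
\begin{itemize}
\item[(a)] $U(t)\vp(H)$ is admissible for $|t|\lesssim R_\lambda/\lambda$.
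\item[(b)] Let $c$ be smooth, zero for $|x|\le a$ and constant near infinity. Then $U(t)\vp(H)c(x/R)$ is admissible for $|t|\le\delta_0a\tau$.
\item[(c)] For $c\in C_c^\infty$, the family $U(t)\vp(H)c(x/R)$, $t\in\R$, is tempered together with its conjugates. It is admissible if $R\lesssim R_\lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) For $\lambda\le1$ this is Proposition \ref{PB} with $\ell\sim1$. Let $\lambda\ge1$ and $R=1$. By the Dyson series, $U(t)$ is admissible for $|t|\lesssim1$. The semiclassical functional calculus \cite[Ch.~8]{DSj} gives $\vp(H)\approx\vp(H)\vp_1(H_0)$. Hence, with $\psi$ Schwartz,
$$\vp(H)\approx\int_{-1}^1\lambda^2\psi(\lambda^2s)\,U(-s)^*\,e^{-isH_0}\vp_1(H_0)\,ds .$$
The right side is admissible by (ii), and the error is tempered by Proposition \ref{PB}. Apply (iv).

(b) By (a) we may assume that $R$ is large. By (v) and (\ref{cap}) the operator is $\approx\sum U_\omega(t)\vp(H_\omega)c(x/R)j_\omega$, and the error is again tempered.

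(c) Complex conjugation reverses time, so let $t>0$. Enlarging $R$ by a constant factor, assume that $R\ge R_\lambda$ and that $c$ is supported in $|x|\le4$. For $t\le T$ use Proposition \ref{PB}. Otherwise, for $2^kT\le t$ let
$$\Omega_k=\sum_\omega U_\omega(t)\vp_1(H_\omega)Z_\omega^{(k)}\vp(H)c(x/R),$$
where $Z_\omega^{(k)}$ is given by Proposition \ref{out} at radius $2^kR$. At that radius, $\Omega_k$ is tempered by Proposition \ref{PB}, and $\Omega_{k+1}-\Omega_k$ is negligible. For the last $k$, the difference $U(t)\vp(H)c(x/R)-\Omega_k$ is both tempered and negligible. By (iv), $U(t)\vp(H)c(x/R)-\Omega_0$ is admissible. Finally $\Omega_0$ is tempered, and by (a) it is admissible if $R\lesssim R_\lambda$.
\end{proof}

Consequently (\ref{word}) is tempered as soon as \emph{each leg with $H_i=H$ either has duration $O(\tau)$ or is adjacent to a cutoff supported in $|x|\lesssim R$.} Below, both ends of every chain of relations $\approx$ to which we apply (iv) are sums of averages of such products, up to good factors.

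We now construct a part of the evolution which avoids the origin. For $R=2^kR_\lambda$, let $\overline\chi_R$ be the transfer operator with $H'=H$, cutoff $\chi_{\le R}$, and a bump supported in $|s|\le\delta_0\tau/8$. Put
$$P_R=\vp_1(H)(\overline\chi_R-\overline\chi_{R/2})\vp_1(H),\qquad \overline\chi_{R_\lambda/2}:=0 .$$
For $R>R_\lambda$, (v) gives
\begin{equation}\label{PR}
P_R\approx\wc_RP_R\wc_R,\qquad\operatorname{supp}\wc_R\subset\{R/4\le|x|\le3R\}.
\end{equation}
So $P_R$ is admissible, by Lemma \ref{legs}(a),(b).

Fix $0<a\le1/100$ and let $s\ge0$. If $R=R_\lambda$ or $s\le\delta_0\tau/4$, put $G_R(s)=1$. Otherwise let $d=\delta_0a\tau/4$. Consider the times $s_k=\delta_0\tau/8+kd\le\min(s,T)$, $0\le k\le m$; their number is bounded. With bumps $\zeta_k$ supported in $[s_k-d,s_k]$, put $G_R(s)=G_m\cdots G_0$, where
$$G_k=\vp_2(H)\int\zeta_k(t)\,e^{itH}(1-\chi_{\le aR})e^{-itH}dt\ \vp_2(H).$$
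For $s<0$ reverse the signs of all these times.

\begin{lemma}\label{G}
The family $\sum_{R\le R_1}U(s)G_R(s)P_R$, with $s,\lambda,R_1$ arbitrary, is admissible.
\end{lemma}
\begin{proof}
Let $s\ge0$. The term $R=R_\lambda$ is covered by Lemma \ref{legs}(a),(c). For the other terms, substitute (\ref{PR}).

If $s<T$, every leg of $U(s)G_R(s)\vp_2(H)\wc_R$ has on its right a cutoff to which Lemma \ref{legs}(b) applies. So $B_R=U(s)G_R(s)P_R$ is admissible. By (v), applied to the last leg and to the whole product, $B_R\approx\wc_R[s]B_R\wc_R$. These terms are summed by (iii) and (iv).

If $s\ge T$, Lemma \ref{reg}(b) gives $G_R(s)P_R\approx\one_{4R}G_R(s)P_R$. Apply Proposition \ref{out} with a bump supported in $[T-d,T]$, and then Lemma \ref{reg}(b) again:
$$U(s)G_R(s)P_R\approx\sum_\omega U_\omega(s)\vp_4(H_\omega)\,\wc_R\big(Z_\omega\vp_3(H)G_R(s)P_R\big)\wc_R .$$
The operator in parentheses is admissible by Lemma \ref{legs}(b), as before. The factor $U_\omega(s)\vp_4(H_\omega)$ does not depend on $R$, so (iii) and (iv) apply once more.
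\end{proof}

Fix $r>0$ and $\vartheta\in C_c^\infty((0,\infty))$, and give $X$ the measure $r^{-n}dx$. For a function $g$ on $S$ and $\eta\in\R$, define the spherical wave
$$E_\eta g(x)=\vartheta(|x|^2/r^2)\,e^{i\eta|x|^2}g(\hat x).$$
The $E_\eta$ form a good family from $S$ to $X$. The Mellin transform diagonalizes $A$, so non-stationary phase gives
\begin{equation}\label{mel}
\big\|\one\big(|A_{\eta'}|\le c\,r^2|\eta-\eta'|\big)E_\eta\big\|\lesssim(r^2|\eta-\eta'|)^{-M}.
\end{equation}

\begin{proposition}\label{sph}
The family $U(t)\vp(H)E_\eta$, where $R_\lambda\lesssim r$, $0<t\lesssim r/\lambda$ and $\eta\in\R$, is good, uniformly in $r$.
\end{proposition}
\begin{proof}
Put $u(s)=e^{-isH}\vp(H)E_\eta$. Let $t_0$ minimize $|1+4\eta s|$ on $[0,t]$. Distinguishing whether $8|\eta|t\le1$ or not, we see that $|1+4\eta s|\ge|s-t_0|/2t$ on $[0,t]$. We claim that, for a small $c>0$,
\begin{equation}\label{foc}
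\|\one_\sigma u(s)\|\lesssim(\lambda\sigma)^{-M},\qquad\sigma=c\lambda|s-t_0|,\quad 0\le s\le t .
\end{equation}
If $\lambda s/r$ is small, this is (v). Otherwise $s\sim t\sim r/\lambda$, and $r^2|\eta+1/4s|\gtrsim\lambda^2|s-t_0|=\lambda\sigma/c$. Then (\ref{foc}) follows from Lemma \ref{prop}(c), at radius $\sigma$, and (\ref{mel}).

Take $a\le c\delta_0/40$, and put $u_0=u(t_0)$. The operators $G_R(-t_0)$ and $G_R(t-t_0)$ involve only times $s$ with $t_0+s\in[0,t]$ and $|s|\ge\delta_0\tau/10$. For these, $\one_{4aR}e^{-isH}u_0\approx0$ by (\ref{foc}). By (v) and Lemma \ref{reg}(b), applied to $e^{-isH}P_Re^{isH}$, also $\one_{2aR}e^{-isH}P_Ru_0\approx0$. Therefore
\begin{equation}\label{Gu}
P_RG_R(-t_0)^*u_0\approx P_Ru_0,\qquad G_R(t-t_0)P_Ru_0\approx P_Ru_0 .
\end{equation}
Let $R_1$ be comparable to a large multiple of $r$, and put $\mathbf G(s)=\sum_{R\le R_1}G_R(s)P_R$. By (v), $\sum_{R\le R_1}P_Ru_0\approx u_0$ at radius $R_1$.

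By (iv) and the first relation in (\ref{Gu}), $e^{it_0H_0}u_0$ differs by a good family from
$$e^{it_0H_0}\mathbf G(-t_0)^*u_0=\Big(\big(U(-t_0)\mathbf G(-t_0)\big)[t_0]\Big)^*\vp(H)E_\eta .$$
So $e^{it_0H_0}u_0$ is good, by Lemma \ref{G}. By the second relation, $e^{itH_0}u(t)$ differs by a good family from
$$\big(U(t-t_0)\mathbf G(t-t_0)\big)[t_0]\;e^{it_0H_0}u_0,$$
which is good by the same lemma.
\end{proof}

Regularity allows us to pass from spherical waves to arbitrary data.

\begin{proposition}\label{key}
Let $R_\lambda\le R\lesssim\lambda t$. Let $Z$ be a transfer operator with $H'=H_\omega$, centred at $t$, whose bump is supported in $[t/2,2t]$. Then the family $Z\vp(H)\wc_{\lambda t}$ is good.
\end{proposition}
\begin{proof}
Let $r\sim\lambda t$ be a power of $2$. Enlarging the cutoff, we may replace it by $\wc_r$. Put $\eta_0=-1/4t$ and $\nu=\ell/r^2\sim\tau/t^2$. Both are $O(\lambda/r)$, so $Z\vp(H)\wc_r$ is $(\eta_0,\nu)$-regular by Lemma \ref{reg}(a),(c). By (vi), with a wider cutoff on the left,
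$$Z\vp(H)\wc_r\approx B:=\wc_rZ\vp(H)\wc_r .$$
The shells $|x|\sim r$ have bounded overlap. So it suffices to prove that $B$ is good for each fixed $r$, uniformly in $r$.

Write $\mu=|x|^2/r^2$. Choose a real $\vartheta$ supported in $(0,L)$ and equal to $1$ on the supports of both cutoffs. For real $k$ put $\eta_k=\eta_0+2\pi k/Lr^2$ and
$$E^k=E_{\eta_k},\qquad \check E^kf=L^{-1}\int\vartheta(\mu)e^{-i\eta_kr^2\mu}f(r\sqrt\mu\;\cdot)\,d\mu .$$
Expansion in Fourier series gives $\sum_{k\in\mathbb Z}E^k\check E^k=\vartheta^2$. For $F\in C_c^\infty(\R)$ let
$$\Pi_F=\sum_kF(k/\ell)E^k\check E^k .$$
This operator is dominated by the maximal function in $\mu$ times $\|F\|_1+\|F''\|_1$, and is therefore good.

Choose $F=1$ on a large interval. For $s$ in the support of the bump, $r^2|\eta_0+1/4s|\lesssim\ell$. So Lemma \ref{prop}(c) and (\ref{mel}), summed over $|k|\ge C\ell$, give $B=B\vartheta^2\approx B\Pi_F$.

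Consider the operators $b_m(k)=\check E^{k+m}BE^k$ on the sphere. Since
$$Z\vp(H)=\int\zeta(s)\,U_\omega(s)^*\,c(x/R)[s]\,U(s)\vp(H)\,ds,$$
Proposition \ref{sph} shows that they form a good family. On $L^2(S)$ we claim that
\begin{equation}\label{sym}
\|\partial_k^jb_m(k)\|\lesssim\ell^{-j}\la m\ra^{-M},\qquad |k|\lesssim\ell .
\end{equation}
Indeed, $(\ell\partial_k)^j$ replaces $B$ by a multiple of its $j$-th commutator $B_j$ with $\nu|x|^2$. Next, $A_{\eta_k}E^k$ has the same form as $E^k$, and $\eta_k-\eta_0=O(\nu)$. By regularity, $A_{\eta_k}^MB_jE^k$ is bounded for every $M$. This says that the radial derivatives of $e^{-i\eta_k|x|^2}B_jE^kg$ are bounded in $L^2$, which gives the decay in $m$.

Let
$$\widehat b_m(y)=\frac1{2\pi\ell}\int F(k/\ell)\,b_m(k)\,e^{-iyk/\ell}dk .$$
These averages form a good family, and by (\ref{sym}) their $L^2$ norms decay rapidly in $(m,y)$. By interpolation, so do their constants for each $p$. Finally, put $F_y(k)=F_1(k)e^{iyk}$, where $F_1\in C_c^\infty$ equals $1$ on $\operatorname{supp}F$. Then
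$$B\Pi_F=\sum_{m,k}F(k/\ell)E^{k+m}b_m(k)\check E^k=\sum_m\int e^{2\pi im\mu/L}\,\widehat b_m(y)\,\Pi_{F_y}\,dy,$$
where $\widehat b_m(y)$ acts in the angular variable. The constant of $\Pi_{F_y}$ is $O(\la y\ra^2)$, so the sum is good.
\end{proof}

All the ingredients of the main theorem are now in place.

\begin{theorem}\label{main}
Let $H$ be given by (\ref{H}), on $\R^N$ or with the centre of mass removed, and assume (A) or (B). For every $1<p<\infty$,
$$\sup_{t\in\R}\|e^{itH_0}e^{-itH}\|_{L^p\to L^p}<\infty,$$
and $W_\pm$, $W_\pm^*$ are bounded on $L^p$. In case (A), $W_\pm$ are isomorphisms of $L^p$.
\end{theorem}
\begin{proof}
We show by induction on the rank that $\{U(t)\}$ is good for every system. In rank zero $U(t)=1$. By (i) we may assume that the $e_\alpha$ span $X$, and by conjugation that $t>0$.

We first prove that $U(t)\vp(H)$ is good. Fix a large $K$. By Lemma \ref{legs}(a) we may assume that $\lambda t\ge KR_\lambda$. Let $R_0$ be the largest $R=2^kR_\lambda$ with $KR\le\lambda t$. Put $Y_R=\chi_R[t]U(t)\vp(H)$, so that
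\begin{equation}\label{dec}
U(t)\vp(H)=\sum_{R\le R_0}Y_R+(1-\chi_{\le R_0})[t]\,U(t)\vp(H).
\end{equation}

\emph{Step 1: $Y_R\wc_{\lambda t}$ is good for $R\lesssim\lambda t$.} For $R\lesssim R_\lambda$, the family $Y_R$ is good by the adjoint of Lemma \ref{legs}(c). For larger $R$, let $Z_\omega$ be the transfer operator with cutoff $\chi_{\le4R}$ and a sufficiently narrow bump centred at $t$. By (v) and (\ref{cap}),
$$Y_R\approx\sum_\omega(\chi_Rj_\omega)[t]\,U_\omega(t)\vp_1(H_\omega)\,Z_\omega\vp(H),$$
and Proposition \ref{key} applies.

\emph{Step 2: the sum in (\ref{dec}).} Let $R_\lambda<R\le R_0$. Lemma \ref{prop}(b), at radius $\eps\lambda t$ and with time reversed, gives $Y_R\approx Y_R\wc_{\lambda t}$. So $Y_R$ is good, and so is the operator $Y'_R$ defined with $\vp_1$ in place of $\vp$.

To sum over $R$ we need a dyadic cutoff on the right. By the complex conjugate of Proposition \ref{out}, and Lemma \ref{reg}(b),
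$$e^{itH}\vp(H)\chi_R\approx\sum_\omega e^{itH_\omega}\vp_1(H_\omega)\,\wc_R\overline Z_\omega\vp(H)\chi_R,$$
where $\overline Z_\omega$ is centred at $-T$. The operator $Z'_\omega=e^{itH_\omega}\overline Z_\omega e^{-itH}$ is a transfer operator centred at $t-T$. As for $Y_R$, we have $Z'_\omega\vp(H)\approx Z'_\omega\vp(H)\wc_{\lambda t}$, because $K$ is large. So $Z'_\omega\vp(H)$ is good by Proposition \ref{key}. Taking adjoints in the last display gives
$$Y_R\approx\sum_\omega\wc_R[t]\;\Big(Y'_R\,\big(Z'_\omega\vp(H)\big)^*U_\omega(t)^*\Big)\;\wc_R[t]\;U_\omega(t)\vp_1(H_\omega).$$
The sum over $R$ is good by (iii) and (iv).

\emph{Step 3: the last term in (\ref{dec}).} We split the input by
$$1=\sum_{R\le R_0}\chi_R+(\chi_{\le K\lambda t}-\chi_{\le R_0})+(1-\chi_{\le K\lambda t}).$$
The third part is covered by Lemma \ref{legs}(b). By (v), the second part reduces to a bounded number of the operators of Step 1, with $R\sim\lambda t$. In the first part, the term $R=R_\lambda$ is covered by Lemma \ref{legs}(c). For the other terms, Proposition \ref{out} and Lemma \ref{reg}(b) give
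$$U(t)\vp(H)\chi_R\approx\sum_\omega U_\omega(t)\vp_1(H_\omega)\;\wc_R\big(Z_\omega\vp(H)\chi_R\big)\wc_R .$$
The operator in parentheses is good, by Proposition \ref{key} with $T$ in place of $t$. We sum by (iii) and (iv). Thus $U(t)\vp(H)$ is good.

\emph{Step 4: the sum over frequencies.} Let $\Delta_\mu=\chi(D/\mu)-\chi(2D/\mu)$. We have
\begin{equation}\label{orth}
\|\vp(H)\Delta_\mu\|_{2\to2}\lesssim\min(\lambda/\mu,\mu/\lambda)^{1/2}.
\end{equation}
For $\mu\ge\lambda$ this follows from $H_0\le H$. Let $\mu\le\lambda$ and $g=\Delta_\mu f$ with $\|f\|_2=1$. By Bernstein's inequality, the $L^2$ norm of $g$ on a slab of width $d$ is $O((\mu d)^{1/2})$. If $\lambda\ge1$, we get $\lambda^{-1}\|H^{1/2}g\|\lesssim(\mu+\mu^{1/2})/\lambda$, which suffices. If $\lambda\le1$, choose a cutoff $\theta$ with $|\nabla\theta|\lesssim\lambda$ which vanishes on $\operatorname{supp}V$ and equals $1$ outside the slabs $|y_\alpha|\le C/\lambda$. Then $\|(1-\theta)g\|$ and $\lambda^{-1}\|H^{1/2}\theta g\|$ are both $O((\mu/\lambda)^{1/2})$. This proves (\ref{orth}).

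Choose $\vp$ such that $\sum_k\vp(\cdot/\lambda_k)=1$ on $(0,\infty)$, where $\lambda_k=(1+\eps/2)^k$. For fixed $i,j$, the family
$$\Delta_{2^i\lambda_k}U(t)\vp(\sqrt H/\lambda_k)\Delta_{2^j\lambda_k}$$
is good, uniformly in $i,j$. By (\ref{orth}), its $L^2$ norms are $O(2^{-(|i|+|j|)/4})$. By interpolation its constants decay exponentially in $|i|+|j|$, for each $p$. We sum over $k$ by (iii), and then over $i,j$. Since $0$ is not an eigenvalue of $H$, the result is $U(t)$. The induction is complete.

In case (A) the assertions on $W_\pm$ follow by strong limits, duality and (ix).

In case (B), choose potentials $V_{ij}$ as in (A) with integrals $c_{ij}$. The bound just proved is independent of $\kappa$ and invariant under dilations. So it holds uniformly for the potentials $\kappa^{-1}V_{ij}(y/\kappa)$. As $\kappa\to0$ these converge to $c_{ij}\delta$ in the norm of operators from $H^1$ to $H^{-1}$. Hence the resolvents converge, the unitary groups converge strongly, and the bound passes to the limit. The wave operators exist by Cook's argument, applied with a cutoff vanishing near the hyperplanes and to data whose Fourier transform is compactly supported away from them. They inherit the bound.
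\end{proof}

We end with two applications, in which $n=N$ or $n=N-1$ is the dimension of the configuration space.

\begin{corollary}[Dispersive and Strichartz estimates]
Assume (A) or (B), and let $2\le p<\infty$. Then
$$\|e^{-itH}f\|_p\le C_p|t|^{-n(1/2-1/p)}\|f\|_{p'} .$$
If moreover $q\ge2$ and $2/q+n/p=n/2$, then $\|e^{-itH}f\|_{L^q(\R;L^p)}\le C\|f\|_2$.
\end{corollary}
\begin{proof}
The first estimate follows from $e^{-itH}=e^{-itH_0}U(t)$ and Theorem \ref{main}. Using it with an exponent larger than $p$, we obtain the second from \cite[Theorem 10.1]{KT}.
\end{proof}
The method says nothing about the endpoint $p=\infty$.

\begin{corollary}[Spectral multipliers]
Assume (A), and let $1<p,q<\infty$. For every bounded Borel function $F$,
$$\|F(H)\|_{L^p\to L^q}\sim\|F(-\Delta)\|_{L^p\to L^q},$$
with constants independent of $F$.
\end{corollary}
\begin{proof}
We have $F(H)=W_+F(H_0)W_+^*$ and $F(H_0)=W_+^*F(H)W_+$. Apply Theorem \ref{main}.
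\end{proof}

\end{document}
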